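\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ol}{\overline}
\newcommand{\wO}{\widehat{\Omega}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\title{Isogenies between degenerating abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that two independent one-parameter families of generically simple abelian varieties which degenerate at a common point share an isogeny factor in only finitely many fibres, unless both are families of elliptic curves. For elliptic curves we prove that the isogenous fibres have large Galois orbits, and deduce new cases of the Zilber--Pink conjecture for curves in $Y(1)^n$.
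\end{abstract}

\bigskip
\centerline{CONTENTS}
\begin{itemize}
\item[1.] Introduction
\end{itemize}
\centerline{I. Heights}
\begin{itemize}
\item[2.] Preliminaries
\item[3.] An equidistribution result
\item[4.] A criterion for polynomially bounded height
\item[5.] Proof of Theorems 1.2 and 1.3
\end{itemize}
\centerline{II. Unlikely intersections}
\begin{itemize}
\item[6.] Counting conjugates
\item[7.] Proof of Theorems 1.1 and 1.4
\item[] References
\end{itemize}

\section{Introduction}

Let $C$ be a smooth, geometrically connected curve over a number field $K\subset\C$, with completion $\ol C$, and let $A$ and $B$ be abelian schemes over $C$. We call $A$ and $B$ {\it independent\/} if the connected algebraic monodromy group of $A\times B$ is the product of those of $A$ and $B$. We say that $A$ {\it degenerates\/} at a point of $\ol C$ if it does not have potentially good reduction there. Let $h$ be a Weil height on $\ol C$ for a divisor of positive degree, and put $d(s)=[K(s):K]$. Homomorphisms between fibres are taken over $\Qb$.

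Our main theorem is a case of the Zilber--Pink conjecture.

\begin{thm}\label{main}
Let $A$ and $B$ be independent, with geometrically simple generic fibres, and suppose that they degenerate at a common point of $\ol C$. Unless both have relative dimension $1$, there are only finitely many $s\in C(\Qb)$ with $\Hom(A_s,B_s)\ne0$.
\end{thm}

Two elliptic curves have to be excluded, since an isogeny between them is a condition of codimension one. The theorem applies, for example, to every Hodge generic curve over $\Qb$ in $\mathcal A_g\times\mathcal A_{g'}$, $(g,g')\neq(1,1)$, whose closure meets the product of the two Baily--Borel boundaries. For $g=g'$ it shows that such a curve meets the Hecke translates of the diagonal in finitely many points. This problem was studied by Orr \cite{Orr}, under hypotheses of another kind, such as an inequality between the degrees of the two projections.

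The Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT} provides the functional transcendence needed for the Zilber--Pink conjecture. By Daw--Ren \cite{DR}, what remains is arithmetic, chiefly a lower bound for Galois orbits. In the situation of Theorem \ref{main}, the estimates of Masser--W\"ustholz reduce this to bounding the height by a power of the degree. We prove such a bound.

\begin{thm}\label{height}
Let $A$ and $B$ be independent, with geometrically simple generic fibres, and suppose that they degenerate at a common point of $\ol C$. There are constants $c,\kappa$ such that
$$h(s)\le c\,d(s)^\kappa$$
for every $s\in C(\Qb)$ with $\Hom(A_s,B_s)\ne0$.
\end{thm}

Here the intersection need not be unlikely, and elliptic curves are allowed. For these we can say a little more. Call a point of $(\PP^1)^2$ a {\it special boundary point\/} if one coordinate is $\infty$ and the other is $\infty$ or a singular modulus.

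\begin{thm}\label{plane}
Let $C\subset Y(1)^2$ be an irreducible curve over $\Qb$ which is not special, and whose closure contains a special boundary point. There are constants $c,\kappa$ with the following property. If the two elliptic curves at $s\in C(\Qb)$ are isogenous, and $N$ is the least degree of an isogeny between them, then
$$\max\{h(s),N\}\le c\,d(s)^\kappa.$$
\end{thm}

Habegger \cite{Hab} conjectured that one modular relation suffices to bound the height on any non-special curve, by $O(\log N)$. This is known when the two coordinates have different degrees \cite{Hab,HP12}. For curves through $(\infty,\dots,\infty)$, Daw--Orr \cite{DO} obtained a bound polynomial in $d(s)$, but they need two modular relations in order to eliminate $2\pi i$. Theorem \ref{plane} needs only one, and so imposes nothing on the coordinates which enter a second relation.

\begin{thm}\label{zp}
Let $C\subset Y(1)^n$ be an irreducible curve over $\Qb$, not contained in a proper special subvariety. Suppose that, of any two disjoint pairs of coordinates, at least one maps $C$ to a curve whose closure contains a special boundary point. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
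\end{thm}

For instance, the hypothesis holds if $n-1$ of the coordinates have a common pole. For $n=4$ it also holds if the coordinates are non-constant and one of them is a finite map on $C$. Relations which share a coordinate are covered by the recent theorem of Papas on $Y(1)^3$ \cite{Pap}, which we use. The new case is that of disjoint pairs.

These results fall short of the Zilber--Pink conjecture, even for curves in $Y(1)^4$. Our method gives nothing at a boundary point $(\infty,a)$ with $a$ not special, and nothing for complete curves. A proof of the whole conjecture has been announced by Alp\"oge; according to \cite{SA} no proof was published, and we make no use of it.

Earlier bounds of the shape of Theorem \ref{height} come from the $G$-function method of Bombieri and Andr\'e \cite{AG}. See \cite{DO,DO2,DOP}, and also \cite{OAI}, where the method is developed to settle the case of curves in $\mathcal A_2$. We use Runge's method instead. A homomorphism $A_s\to B_s$ lifts $s$ rationally to a cover of level $\ell$, for every prime $\ell$. This divides the places at which $s$ is close to the degenerate fibre into two classes. If $h(s)$ is large, the divisions given by different primes are almost independent. However, nearly all the proximity is carried by $O(d(s))$ places, and so few places cannot support many pairwise independent events.

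The equidistribution behind this argument is a uniform version of Bombieri's decomposition theorem \cite{Bom}. We derive it from the Hodge index theorem, using Green functions of discs as in Bost \cite{Bost}. Runge's method on modular curves is due to Bilu--Parent \cite{BP}. Level covers were used by Cadoret--Tamagawa \cite{CT} to prove finiteness for points of bounded degree. The fact that an isogeny behaves in the same way at all finite places near a cusp is central to \cite{DO}.

Below, $c$ and $\kappa$ denote constants depending only on the fixed data. Their values may change from line to line.

\bigbreak
\centerline{I. Heights}
\bigskip

In this part we prove Theorems \ref{height} and \ref{plane}.

\section{Preliminaries}

\subsection{Places and heights}
For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, put $w_v=[F_v:\Q_v]/[F:\Q]$, and let $\C_v$ be the completed algebraic closure of $F_v$. For $\xi\in F^\times$ we have $h(\xi)=\sum_vw_v\log^+|\xi|_v^{-1}$.

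Any two heights on a curve, for divisors of positive degree, are bounded linearly in terms of each other. In all our statements we may therefore enlarge $K$, remove finitely many points from $C$, or pass to a finite cover.

\subsection{Covers of discs}
We say that a finite cover of an open disc $|t|<r$ over $\C_v$ is {\it split\/} if it is a disjoint union of discs, each mapping by $u\mapsto u^E$ for some $E$. At an infinite place, every normal cover which is \'etale outside $0$ is split. At a finite place the disc must be shrunk. The following estimate is of the type proved by Dwork--Robba \cite{DwR}.

\begin{lemma}\label{split}
Let $v$ be finite. Let $Y$ be a finite normal cover of the disc $|t|<r$ which, away from $0$, is a torsor under a group of order $n$. Let $E$ be the ramification index over $0$. Then $Y$ is split over $|t|<r|n|_v^{2E}$.
\end{lemma}

\begin{proof}
The normalized pull-back by $u\mapsto u^E$ is \'etale. If it splits over a disc, then comparing degrees shows that each of its discs maps isomorphically to a component of $Y$ over the image disc. So we may assume $E=1$. By exhausting the disc and rescaling, we may also assume that $Y$ is given by a finite \'etale algebra $\mathcal O$ over $\C_v\langle t\rangle$.

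Let $p$ be the residue characteristic and $F_0$ the completed fraction field of $\C_v\langle t\rangle$ for the Gauss norm. Then $\mathcal O\otimes F_0$ is a product of copies of a Galois extension $F'$ of $F_0$, of degree dividing $n$. With $\partial=d/dt$, the Taylor map
$$T(f)=\sum_{k\ge 0}\frac{\partial^kf}{k!}z^k$$
is a ring homomorphism $F'\to F'[[z]]$. Say that an intermediate field {\it has radius\/} $\rho$ if $T(f)$ converges on $|z|<\rho$ for all its elements $f$. In that case $T(f)$ is invertible on this disc for $f\neq0$, and hence
\begin{equation}\label{cauchy}
|\partial^kf/k!|\le|f|\,\rho^{-k}.
\end{equation}

The field $F_0$ has radius $1$. By Hensel's lemma, so has the maximal unramified subextension $F_1$ of $F'$. The value group of $F_0$ is divisible, so $\Gal(F'/F_1)$ is a $p$-group. Thus $F'$ arises from $F_1$ by at most ${\rm ord}_p(n)$ successive extractions of $p$th roots. The series $(1+x)^{1/p}$ converges for $|x|<|p|^2$, so by \eqref{cauchy} each extraction costs at most a factor $|p|^2$ in the radius. Hence $F'$ has radius $|n|_v^2$.

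The supremum norm on $\mathcal O$ is the maximum of the absolute values on the factors of $\mathcal O\otimes F_0$. So \eqref{cauchy} holds for this norm with $\rho=|n|_v^2$. Taylor expansion at the $n$ points over $0$ now gives $n$ distinct sections over $|t|<|n|_v^2$. They are disjoint because the cover is \'etale.
\end{proof}

\subsection{Intersection numbers}
We use integrable adelic divisors $\ol D=(D,(g_v))$ on a smooth projective curve over a number field; see \cite{CL,YZ}. Intersection numbers are normalized to be unchanged by field extension. If $D$ and $D'$ have disjoint supports, and $\mu'_v$ is the curvature measure of $\ol{D'}$, then
\begin{equation}\label{inter}
\ol D\cdot\ol{D'}=\sum_vw_v\Big(g'_v(D)+\int g_v\,d\mu'_v\Big).
\end{equation}
By the Hodge index theorem of Faltings and Hriljac, in the form of \cite[Theorem 1.3]{YZ}, the pairing is negative semidefinite on adelic divisors of degree zero.

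Let $r_v\in|\C_v^\times|$ be radii, almost all equal to $1$. A point $a\in\mathbb A^1$, with Green functions $\log^+(r_v/|t-a|_v)$, defines an adelic divisor $\ol a$ on $\PP^1$. It is linearly equivalent to $\infty$ with Green functions $\log\max\{r_v,|t-a|_v\}$. So \eqref{inter} gives
\begin{equation}\label{self}
\ol a^{\,2}=\sum_vw_v\log r_v.
\end{equation}

\section{An equidistribution result}

Fix a finite set $\mathcal B\subset K$ containing $0$. Let $\pi:Y\to\PP^1$ be a Galois cover of degree $n$, with $Y$ a smooth connected projective curve over $\Qb$, and suppose $\pi$ is \'etale outside $\mathcal B\cup\{\infty\}$. Put $\epsilon_v=|n|_v^2$ for finite $v$, and $\epsilon_v=1/2$ for infinite $v$. We call radii $r_v$ as above, indexed by the places of $K$, {\it admissible\/} for $\pi$ if
$$r_v\le\epsilon_v^{\,n}\min\big(\{1\}\cup\{|\beta|_v:0\ne\beta\in\mathcal B\}\big).$$
Put $R=-\sum_vw_v\log r_v$. Then $R\ge\log2$, and there are admissible radii with $R\le cn^2$. By Lemma \ref{split}, the preimage of $|t|_v<r_v$ consists of one disc about each point of $\pi^{-1}(0)$.

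Let $y\in Y(\Qb)$, with $\xi=\pi(y)\notin\mathcal B\cup\{\infty\}$. Take a number field $F\supset K$ over which $Y$, the deck transformations, $y$ and the points of $\pi^{-1}(0)$ are defined. For a place $v$ of $F$ put
$$\lambda_v=w_v\log^+\frac{r_v}{|\xi|_v},\qquad\Lambda=\sum_v\lambda_v.$$
Note that $\Lambda\ge h(\xi)-R$. If $\lambda_v>0$, then $y$ lies in the disc about a unique point $Q_v\in\pi^{-1}(0)$.

\begin{prop}\label{equi}
If $\Sigma\subset\pi^{-1}(0)$ and $\theta=\#\Sigma/\#\pi^{-1}(0)$, then
$$\Big|\sum_{v:\,Q_v\in\Sigma}\lambda_v-\theta\Lambda\Big|\le c\sqrt{nR\,(h(\xi)+n)},$$
where $c$ depends only on $\mathcal B$.
\end{prop}

\begin{proof}
Let $\ol0$ be the adelic divisor defined by the radii $r_v$. Let $\ol\xi$ be the one defined by the radii
$$r'_v=\epsilon_v\min\big(\{1\}\cup\{|\xi-\beta|_v:\beta\in\mathcal B\}\big).$$
By \eqref{self}, $-\ol0^{\,2}=R$ and $0\le-\ol\xi^{\,2}\le c(h(\xi)+n)$. By Lemma \ref{split}, $\pi$ is split over each disc $|t-\xi|_v<r'_v$.

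We decompose
$$\pi^*\ol0=\sum_{\pi(Q)=0}\ol Q,\qquad\pi^*\ol\xi=\sum_{\pi(y')=\xi}\ol{y'}.$$
Each summand consists of one point, with its multiplicity, and of the pulled-back Green function on the disc about that point, extended by zero. These are integrable adelic divisors. At a finite place they come from a model: normalize in $Y$ the model of $\PP^1$ on which the given disc is a residue disc, and take the connected components of the pulled-back section. At an infinite place their metrics are continuous and semipositive.

The curvature of each summand is supported on the boundary of its disc, where all the Green functions from the same fibre vanish. By \eqref{inter}, distinct summands from one fibre are orthogonal. The deck group permutes them transitively, and $(\pi^*\ol a)^2=n\,\ol a^{\,2}$. Therefore the divisors
$$\ol D=\sum_{Q\in\Sigma}\ol Q-\theta\,\pi^*\ol0,\qquad\ol{D'}=\ol y-\frac1n\pi^*\ol\xi,$$
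which have degree zero, satisfy
$$\ol D^{\,2}=-n\theta(1-\theta)R,\qquad\ol{D'}^{\,2}=\Big(1-\frac1n\Big)\ol\xi^{\,2},\qquad\ol D\cdot\pi^*\ol\xi=0.$$
The Hodge index theorem and the Cauchy--Schwarz inequality give
$$(\ol D\cdot\ol y)^2=(\ol D\cdot\ol{D'})^2\le c\,nR\,(h(\xi)+n).$$

It remains to compute $\ol D\cdot\ol y$. Let $g_v$ be the Green function of $\ol D$. The discs about $y$ avoid $\pi^{-1}(0)$, so by \eqref{inter} we have $\ol D\cdot\ol y=\sum_vw_v\int g_v\,d\mu_{y,v}$, where $\mu_{y,v}$ is a probability measure on the boundary of the disc about $y$. At a finite place, $|t|_v$ is constant on this disc, and hence $g_v$ is constant on its closure. At an infinite place, $|t|_v$ varies there by at most a factor $3$, so $g_v$ varies by a bounded amount. Thus
$$\ol D\cdot\ol y=\sum_vw_vg_v(y)+O(1)=\sum_{v:\,Q_v\in\Sigma}\lambda_v-\theta\Lambda+O(1),$$
with an absolute implied constant. The proposition follows.
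\end{proof}

\section{A criterion for polynomially bounded height}

Let $P\in\ol C(K)$ be a point outside $C$. Let $\mathcal P$ be a set of primes of positive lower density. For each $\ell\in\mathcal P$, let $\V_\ell$ be a lisse sheaf of free $\Z_\ell$-modules on $C$, of fixed rank $b$, with geometric generic stalk $V_\ell$. Let $I$ be a geometric inertia group at $P$. Then $V_\ell^I$ is the stalk at $P$ of the direct image of $\V_\ell$, and $\Gal(\Qb/K)$ acts on it. Let $\Gamma_\ell$ and $\Gamma_{\ell\ell'}$ be the groups through which the geometric fundamental group acts on $V_\ell/\ell$ and on $V_\ell/\ell\times V_{\ell'}/\ell'$.

Fix a finite set $S$ of places of $K$, containing the infinite ones. We say that a Galois-stable submodule $W\subset V_\ell^I$ has {\it nonzero weight\/} if, at every $v\notin S$ not dividing $\ell$, it is unramified and no eigenvalue of Frobenius is a root of unity.

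\begin{thm}\label{crit}
Suppose that the following hold, for some constant $c_0$.
\begin{itemize}
\item[(i)] $\Gamma_{\ell\ell'}=\Gamma_\ell\times\Gamma_{\ell'}$ for distinct $\ell,\ell'\in\mathcal P$.
\item[(ii)] For every $\ell\in\mathcal P$ and every nonzero linear form $x$ on $V_\ell/\ell$, there is $W\subset V_\ell^I$ of nonzero weight such that the proportion $\theta$ of $\gamma\in\Gamma_\ell$ with $x(\gamma W)=0$ satisfies $0<\theta\le c_0/\ell$.
\end{itemize}
Then there are constants $c,\kappa$ with the following property. Let $L/K$ be finite and $s\in C(L)$. If, for every $\ell\in\mathcal P$, the stalk $\V_{\ell,s}$ carries a nonzero $\Gal(\Qb/L)$-invariant $\Z_\ell$-linear form, then $h(s)\le c[L:K]^\kappa$.
\end{thm}

\begin{proof}
Choose a non-constant $t\in K(C)$ whose only zero is $P$. Enlarging $K$, choose $\mathcal B$ so that $\mathcal B\cup\{\infty\}$ contains the branch values of $t$ and the image of $\ol C\setminus C$. Put $\xi=t(s)$ and $d=[L:K]$. We may assume $\xi\notin\mathcal B\cup\{\infty\}$, and it suffices to bound $h(\xi)$.

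Scale the invariant form $x_\ell$ so that it is nonzero modulo $\ell$. Its reduction defines a $\Gamma_\ell$-orbit of forms on $V_\ell/\ell$. Let $W_\ell$ and $\theta_\ell$ be given by (ii) for this orbit.

\medskip\noindent{\it Step 1: choice of primes.}
Let $S_L$ be the set of places of $L$ above $S$, and put $k=d\cdot\#S+1$, so that $k>\#S_L$. Let $\ell_1<\dots<\ell_k$ be the first $k$ primes of $\mathcal P$ exceeding $2c_0$. Then $\ell_k^{-b^2}\le\theta_{\ell_i}\le1/2$. Put
$$\eta=\frac{\ell_k^{-b^2}}{11k},$$
and let $\ell_{k+1},\ell_{k+2}$ be the first two primes of $\mathcal P$ exceeding both $\ell_k$ and $c_0/\eta$. All these primes are at most $cd^\kappa$.

Let $m$ be one of these primes or a product of two distinct ones. Take the connected cover of $C_{\Qb}$ with group $\Gamma_m$, and let $Y_m\to\PP^1$ be the completed Galois closure of its composite with $t$. Its degree is at most $m^c$. Taking a minimum over all $m$, we obtain radii $r_v$ which are admissible for every $Y_m$ and satisfy $R\le cd^\kappa$.

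Define $\lambda_v$ and $\Lambda$ as in \S3, for the places of $L$. If $\Lambda=0$ then $h(\xi)\le R$ and we are done. Otherwise $\mu(v)=\lambda_v/\Lambda$ is a probability measure. From now on we consider only places in its support.

\medskip\noindent{\it Step 2: the events.}
Let $\ell$ be one of the chosen primes, and embed $\Qb$ in $\C_v$ over $L$. The set $\Delta_v=\{|t|_v<r_v\}\subset\ol C$ is a disc which contains $P$ and $s$. Each component of $Y_\ell$ above it has a single point over $P$, so the Galois group of that component is an inertia group. Hence every $w\in(V_\ell/\ell)^I$ extends uniquely to a section of $\V_\ell/\ell$ over $\Delta_v\setminus\{P\}$. Write $w(s)$ for its value at $s$, and put
$$E_\ell=\{v: x_\ell(w(s))\equiv0\bmod\ell\ \text{ for all }w\in W_\ell\}.$$
Since $W_\ell$ is Galois-stable and $x_\ell$ is invariant, this condition does not depend on the embedding chosen above $v$.

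Now fix $y\in Y_m$ above $s$, with $\ell\mid m$. The pull-back of $\V_\ell/\ell$ to $Y_m$ is constant, and evaluation at $y$ turns $x_\ell$ into a form on $V_\ell/\ell$. Let $Q_0\in Y_m$ be the point over $P$ corresponding to $I$. The group ${\rm Aut}(Y_m/\ol C)$ surjects onto $\Gamma_m$. It acts transitively on the fibre over $0$, because $P$ is the only zero of $t$. On the disc about $\gamma Q_0$, the section $w$ pulls back to the constant $\gamma w$. So if $Q_v=\gamma Q_0$, then $v\in E_\ell$ exactly when $x_\ell(\gamma W_\ell)\equiv0 \bmod \ell$.

Thus $E_\ell$ is defined by a subset of the fibre in $Y_\ell$ of relative size $\theta_\ell$. By (i), $E_\ell\cap E_{\ell'}$ is defined by a subset of the fibre in $Y_{\ell\ell'}$ of relative size $\theta_\ell\theta_{\ell'}$. Apply Proposition \ref{equi} to these subsets, and recall that $\Lambda\ge h(\xi)-R$. We find that either $h(\xi)\le cd^\kappa$, or
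\begin{equation}\label{indep}
|\mu(E_\ell)-\theta_\ell|\le\eta,\qquad|\mu(E_\ell\cap E_{\ell'})-\theta_\ell\theta_{\ell'}|\le\eta
\end{equation}
for all distinct chosen primes $\ell,\ell'$. We show that \eqref{indep} is impossible.

\medskip\noindent{\it Step 3: the places outside $S$.}
We claim that $v\in E_\ell$ whenever $v\notin S_L$ and $v\nmid\ell$. For every $j$, the sheaf $\V_\ell/\ell^j$ is trivialized by a Galois cover of $Y_\ell$ whose degree is a power of $\ell$. As $|\ell|_v=1$, Lemma \ref{split} shows that this cover is split over the whole of each disc of $Y_\ell$ above $\Delta_v$. So sections extend as in Step 2 modulo every power of $\ell$, and we obtain a map
$$V_\ell^I\to\V_{\ell,s},\qquad w\mapsto w(s).$$
By uniqueness of the extensions, this map commutes with the decomposition group at $v$. Hence $w\mapsto x_\ell(w(s))$ is a form on $W_\ell$ fixed by a power of Frobenius. It vanishes because $W_\ell$ has nonzero weight. This proves the claim.

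Every place outside $S_L$ therefore lies in $E_{\ell_{k+1}}\cup E_{\ell_{k+2}}$. By \eqref{indep}, these places have total measure at most $4\eta$.

\medskip\noindent{\it Step 4: conclusion.}
Write $E_i$ and $\theta_i$ for $E_{\ell_i}$ and $\theta_{\ell_i}$, $1\le i\le k$. By \eqref{indep} and Step 3,
$$\big|\mu(E_i\cap E_j\cap S_L)-\theta_i\theta_j-\delta_{ij}\theta_i(1-\theta_i)\big|\le5\eta.$$
Since $k>\#S_L$, there are real numbers $a_i$ with $\sum a_i^2=1$ such that $\sum a_i{\bf 1}_{E_i}$ vanishes on $S_L$. Then
\begin{align*}
0=\int_{S_L}\Big(\sum_i a_i{\bf 1}_{E_i}\Big)^2d\mu
&\ge\Big(\sum_ia_i\theta_i\Big)^2+\sum_ia_i^2\theta_i(1-\theta_i)-5k\eta\\
&\ge\Big(\frac12-\frac5{11}\Big)\ell_k^{-b^2}>0,
\end{align*}
a contradiction.
\end{proof}

\section{Proof of Theorems \ref{height} and \ref{plane}}

\subsection{Monodromy}
Let $A,B$ be independent, and let $P\in\ol C\setminus C$. After a finite base change, $P$ is $K$-rational, and $A$ and $B$ have semistable reduction at $P$ with split tori. Let $H_A$ be the first integral homology group of a fibre near $P$, and let $\Gamma_A$ be its monodromy group. The local monodromy is $1+N_A$, with $N_A^2=0$, and $N_A\ne0$ exactly when $A$ degenerates at $P$. By \cite[Exp.~IX, \S\S2--3]{SGA}, the inertia invariants of the Tate module form the Tate module of the semi-abelian special fibre. In this module $\im N_A$ spans the toric part rationally, so $\Gal(\Qb/K)$ acts on $\im N_A\otimes\Z_\ell$ by the cyclotomic character. We use the same notation for $B$.

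The connected algebraic monodromy group $G=G_A\times G_B$ is semisimple \cite[\S4.2]{Del}. Let $\widetilde G$ be its simply connected cover. The monodromy group is finitely generated, so after a further finite cover it lies in the image of $\widetilde G(\Q)$. By strong approximation \cite[Theorem 5.4]{Nori}, for distinct large primes $\ell,\ell'$ its reduction modulo $\ell\ell'$ is the image of $\widetilde G(\F_\ell)\times\widetilde G(\F_{\ell'})$.

We apply Theorem \ref{crit} to
$$\V_\ell=(T_\ell A\otimes T_\ell B)(-1)$$
for large $\ell$. Condition (i) has just been verified. Moreover $\Gamma_A$ and $\Gamma_B$ act independently modulo $\ell$.

A nonzero $\phi:A_s\to B_s$ is defined over an extension $L$ of $K(s)$ of bounded degree. If $e$ is the Weil pairing of a polarization of $B$, then $u\otimes u'\mapsto e(\phi u,u')$ is a nonzero invariant form on $\V_{\ell,s}$ for every $\ell$. So for both height bounds it remains only to verify (ii).

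\subsection{Proof of Theorem \ref{height}}
Take for $P$ the common point of degeneration.

\begin{lemma}\label{span}
The $\Gamma_A$-translates of $\im N_A$ span $H_A\otimes\Q$, and likewise for $B$.
\end{lemma}

\begin{proof}
The isotypic components of the local system are subvariations of Hodge structure \cite[\S4.2]{Del}, and so come from abelian subschemes. By simplicity there is only one. Hence $N_A$ is nonzero on every irreducible summand, and each such summand is spanned by the translates of its image under $N_A$.
\end{proof}

Let $a$ and $a'$ run over bases of $\im N_A$ and $\im N_B$. Each $a\otimes a'$ spans a submodule of $V_\ell^I$ isomorphic to $\Z_\ell(1)$, which has nonzero weight. By Lemma \ref{span}, used twice for $A$ and once for $B$, the tensors
$$g_1N_Ag_2a\otimes g_3a',\qquad g_1,g_2\in\Gamma_A,\quad g_3\in\Gamma_B,$$
span $H_A\otimes H_B\otimes\Q$. They therefore span $V_\ell/\ell$ for all large $\ell$.

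Given a nonzero form $x$ on $V_\ell/\ell$, choose one of these tensors on which $x$ does not vanish. Let $W$ be spanned by $a\otimes a'$, and put $f(\gamma)=x(\gamma(a\otimes a'))$. At the elements $(g_1(1+N_A)^jg_2,\,g_3)$ of $\Gamma_\ell$, the function $f$ takes the values
$$x(g_1g_2a\otimes g_3a')+j\,x(g_1N_Ag_2a\otimes g_3a'),\qquad j\in\F_\ell.$$
So $f$ has a zero, which gives $\theta>0$, and $f$ is not identically zero. It is a polynomial of bounded degree on the reduction of $\widetilde G$, which is geometrically irreducible. By the Lang--Weil estimates it vanishes on a proportion $O(1/\ell)$ of $\widetilde G(\F_\ell)$, and hence of $\Gamma_\ell$. This proves (ii), and with it the theorem.\qed

\subsection{Proof of Theorem \ref{plane}}
Both coordinates are non-constant, for otherwise $C$ would be special. On a finite cover they are the $j$-invariants of elliptic schemes $A$ and $B$. Since $C$ is not special, Andr\'e's normality theorem \cite[\S5]{AM} gives $G={\rm SL}_2\times{\rm SL}_2$. If the boundary point is $(\infty,\infty)$, the height bound is a case of Theorem \ref{height}.

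Otherwise we may suppose that $A$ degenerates at $P$, and that $B$ has a smooth fibre $B_P$ with complex multiplication defined over $K$. Let $\mathcal P$ consist of the large primes which split in the CM field, and let $S$ contain the places of bad reduction of $B_P$. For $\ell\in\mathcal P$, let $a'$ generate a Galois-stable direct summand of rank one in $T_\ell B_P$. Let $a$ generate $\im N_A$.

The module $W$ spanned by $a\otimes a'$ in $V_\ell$ is isomorphic to that summand. It has nonzero weight by Hasse's theorem. For a nonzero form $x$, the number $\theta$ is the proportion of pairs of lines in $\F_\ell^2$ which are orthogonal for $x$. This lies between $1/(\ell+1)$ and $2/(\ell+1)$. So (ii) holds, and the height bound follows.

Finally, the Faltings height satisfies $h_F(A_s)\le c\max\{1,h(s)\}$. The isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} bounds $N$ polynomially in $h_F(A_s)$ and $d(s)$, which gives the bound for $N$.\qed

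\bigbreak
\centerline{II. Unlikely intersections}
\bigskip

In this part we pass from height bounds to finiteness.

\section{Counting conjugates}

Let $X$ be a principally polarized abelian scheme over $C$, of relative dimension $g$. Its multivalued period map $\tau$ takes values in the Grassmannian of Lagrangian subspaces of $\C^{2g}$. Let $\wO$ be the Zariski closure of its image. By analytic continuation, $\wO$ is also the Zariski closure of the image of any germ of $\tau$.

For a tuple $u$ of $2g\times2g$ matrices, let $Z(u)\subset\wO$ be the closed set of subspaces stable under $u$. We call $s$ {\it unlikely\/} if
$$\dim_{\tau(s)}Z(u)\le\dim\wO-2$$
for a tuple $u$ spanning $\End(X_s)\otimes\Q$. The next proposition is the Pila--Zannier argument, in the form developed by Habegger--Pila \cite{HP12,HP16}.

\begin{prop}\label{count}
A $\Gal(\Qb/K)$-stable set of unlikely points on which $h(s)\le c\,d(s)^\kappa$ is finite.
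\end{prop}

\begin{proof}
We may assume that the local monodromies are unipotent. Cover $C(\C)$ by finitely many open discs and sectors at the punctures, on each of which a branch of $\tau$ is definable in $\R_{\rm an,exp}$. On a sector with parameter $q$, the Hodge norms of a flat integral frame and its dual are bounded by a power of $|\log|q||$. Both facts follow from the nilpotent orbit theorem and the norm estimates of \cite{Sch}.

Let $s$ belong to the set, and put $d=d(s)$. By \cite[Theorem and \S6]{MW}, the discriminant of $\End(X_s)$ for the Rosati form $\Tr(uu^\dagger)$ is bounded polynomially in $d$ and $h_F(X_s)$. Also $h_F(X_s)\le c\max\{1,h(s)\}$ by \cite{Fal}. The Rosati form is integral and positive definite. So Minkowski's theorem gives endomorphisms $u_1,\dots,u_{4g^2}$ spanning $\End(X_s)\otimes\Q$, with $\Tr(u_iu_i^\dagger)\le cd^\kappa$.

The same bound holds at all conjugates of $s$. At a conjugate lying in a sector, Liouville's inequality gives $|\log|q||\le cd\max\{1,h(s)\}$. Hence, in the flat frames, the conjugates of the $u_i$ are integer matrices with entries at most $cd^\kappa$.

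One set $U$ of our cover contains at least $d/c$ conjugates of $s$. Consider the definable set
$$\big\{(u,p)\in M_{2g}(\R)^{4g^2}\times U:\ \tau(p)\in Z(u),\ \dim_{\tau(p)}Z(u)\le\dim\wO-2\big\}.$$
It has points with $u$ integral of height at most $cd^\kappa$ above at least $d/c$ distinct $p$. Suppose that $d$ is large. Then, by the version of the Pila--Wilkie theorem in \cite[Corollary 7.2]{HP16}, the set contains a continuous path $(u(\cdot),p(\cdot))$ with $u(\cdot)$ semialgebraic and $p(\cdot)$ non-constant.

Let $\Phi$ be the complex Zariski closure of the path $u(\cdot)$, so that $\dim\Phi\le1$. The variety $\{(u,z)\in\Phi\times\wO:z\in Z(u)\}$ has local dimension at most $\dim\wO-1$ at each point $(u,\tau(p))$ of the path. So $\tau$ maps the path $p(\cdot)$ into a proper closed subset of $\wO$. By the identity theorem it maps all of $U$ there, which is a contradiction.

Thus $d$ is bounded. Then so is $h(s)$, and Northcott's theorem applies.
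\end{proof}

\section{Proof of Theorems \ref{main} and \ref{zp}}

\subsection{Proof of Theorem \ref{main}}
After a finite base change and isogenies, $A$ and $B$ are principally polarized and are as in \S5.1. Take $X=A\times B$. By Theorem \ref{height} and Proposition \ref{count}, it is enough to prove the following.

\begin{lemma}
If $\Hom(A_s,B_s)\ne0$ and $s$ is not unlikely, then $A$ and $B$ have relative dimension $1$.
\end{lemma}

\begin{proof}
The period map takes values in a single orbit $\Omega_A\times\Omega_B$ of $G(\R)^+$; see \cite[\S5]{AM} and \cite[\S3]{Moo}. The variety $\wO$ is stable under monodromy, so it is the corresponding orbit of $G(\C)$. Its tangent space at $\tau(s)$ is $\fg_A^{-1,1}\oplus\fg_B^{-1,1}$, where $\fg_A,\fg_B$ are the Lie algebras of $G_A,G_B$.

Let $\phi:H_A\otimes\Q\to H_B\otimes\Q$ come from a nonzero homomorphism at $s$. The Zariski tangent space to the locus where $\phi$ preserves the Hodge filtrations lies in the kernel of
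$$(\alpha,\beta)\mapsto\phi\alpha-\beta\phi.$$
Put $L_A=\phi\,\fg_A^{-1,1}$ and $L_B=\fg_B^{-1,1}\phi$. Since $s$ is not unlikely, $\dim(L_A+L_B)\le1$.

Suppose $L_A\subset L_B$. Then $\ker\phi$ is stable under $\fg_A^{-1,1}$ and its complex conjugate. These generate the Lie algebra of a real group which acts transitively on $\Omega_A$. So $\ker\phi$ is a Hodge substructure at every point of $\Omega_A$. The very general fibre of $A$ is simple, so $\ker\phi=0$. Hence $\dim L_A=\dim\Omega_A$, and this is positive because the monodromy is infinite. In the same way, if $L_B\subset L_A$, then $\phi$ is surjective and $\dim L_B=\dim\Omega_B>0$.

In particular, neither $L_A$ nor $L_B$ is zero. They are therefore equal, and $\dim\Omega_A=\dim\Omega_B=1$.

Let $\fm\subset\fg_A$ be the $\Q$-ideal generated by $N_A$. The nilpotent element $N_A$ is rational, so it has a nonzero component in every simple factor of $\fm_\R$. Hence none of these factors is compact. As $\dim\Omega_A=1$, we get $\fm\cong\mathfrak{sl}_2$ over $\Q$. By Lemma \ref{span}, the $\fm$-module $H_A\otimes\Q$ has no trivial summand.

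At any point of $\Omega_A$, the operator defining the Hodge grading of $H_A\otimes\C$ is the sum of a nonzero semisimple element of $\fm_\C$ and a semisimple operator commuting with $\fm$. It has only two eigenvalues. This forces $H_A\otimes\Q$ to be a sum of two-dimensional $\fm$-modules, and forces the commuting operator to be scalar. Each two-dimensional summand is then a Hodge substructure at every point. By simplicity, $H_A$ has rank $2$. The same argument applies to $B$.
\end{proof}

This proves Theorem \ref{main}.

\subsection{Proof of Theorem \ref{zp}}
By \cite[Theorem 2]{HP12}, only finitely many points of $C$ lie on special subvarieties of codimension at least $2$ which have a constant coordinate; see also \cite[\S1.A]{DO}. The remaining points satisfy modular relations in two distinct pairs of coordinates.

Suppose the pairs overlap. Project to the three coordinates involved. The image lies in no proper special subvariety of $Y(1)^3$. If it is a point, the relations never hold. If it is a curve, then the projection has finite fibres, and finiteness follows from \cite[Theorem 1.1]{Pap}, which is the Zilber--Pink conjecture for curves in $Y(1)^3$.

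Suppose the pairs are disjoint. Number them $\{1,2\}$ and $\{3,4\}$, so that the first satisfies the boundary hypothesis. The points in question form a Galois-stable set. Theorem \ref{plane}, applied to the first pair, shows that they satisfy $h(s)\le c\,d(s)^\kappa$.

On a finite cover of $C$, let $X$ be the product of the four elliptic schemes. By \cite[\S5]{AM}, its connected algebraic monodromy group has one factor ${\rm SL}_2$ for each non-constant coordinate. So $\wO$ has one factor $\PP^1$ for each such coordinate, and is a point in the others. The two isogenies impose equations $\tau_2=\gamma\tau_1$ and $\tau_4=\gamma'\tau_3$. Each involves a non-constant coordinate, since $C$ lies in no proper special subvariety, and they involve disjoint sets of variables. Hence the points are unlikely, and Proposition \ref{count} shows that they are finite in number.\qed

\end{document}
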